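\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem*{defintro}{Definition}

\newcommand{\st}{\mathrm{st}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}

\title{Measure equivalence and commensurability of right-angled Artin groups are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
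\maketitle

\begin{abstract}
We show that no algorithm can decide, given two finite graphs, whether the associated right-angled Artin groups are measure equivalent, and that none can decide whether they are commensurable. Both problems are already undecidable for transvection-free graphs without induced squares. Orbit equivalence and $W^*$-equivalence of right-angled Artin groups are undecidable as well.

The proof attaches a random stretch factor to every standard generator in a measure equivalence coupling. The defining graphs impose equations on the joint law of these factors, and these equations can encode the infinite Post correspondence problem.
\end{abstract}

\section*{Introduction}

Following Gromov \cite{Gro}, one calls two countable groups \emph{measure equivalent} when they have commuting, free, measure-preserving actions on a standard measure space, each with a fundamental domain of finite positive measure. Such a space is a \emph{coupling}. The most elementary examples come from \emph{commensurable} groups, i.e.\ groups with isomorphic finite-index subgroups. The classification up to measure equivalence is known for several natural families, including amenable groups \cite{OW}, higher rank lattices \cite{Fur}, mapping class groups \cite{Kid} and Baumslag--Solitar groups \cite{GPTTW}.

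This paper deals with right-angled Artin groups. For a finite simple graph $\Gamma$, the group $G_\Gamma$ has one generator for each vertex and one commutation relation for each edge. The graph is \emph{transvection-free} if the link of a vertex is never contained in the star of another vertex. Horbez and Huang proved in \cite{HH} that the extension graph of Kim and Koberda is a measure equivalence invariant of transvection-free right-angled Artin groups. They deduced that measure equivalence reduces to isomorphism when the outer automorphism groups are finite, and asked for a classification beyond this case. Escalier and Horbez \cite{EH} later adapted the invariant to graphs with transvections, and Horbez and Huang \cite{HH3} completed the classification when one of the two outer automorphism groups is finite.

\paragraph*{Main theorem.} We prove that there is no effective classification in general, even within the transvection-free class.

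An instance of the \emph{infinite Post correspondence problem} is a pair of morphisms $\sigma_1,\sigma_2:\mathsf A^*\to\mathsf B^*$ between finitely generated free monoids, sending letters to nonempty words. A \emph{solution} is a right-infinite word $\omega$ such that $\sigma_1(\omega)=\sigma_2(\omega)$. The existence of a solution is undecidable by a theorem of Ruohonen \cite{Ruo}, and is in fact $\Pi^0_1$-complete \cite{Fin}.

\begin{theointro}\label{theo:main}
There is an algorithm which takes an instance of the infinite Post correspondence problem and returns two finite, connected, transvection-free graphs $\Gamma_1,\Gamma_2$ without induced squares, for which the following are equivalent.
\begin{enumerate}
\item The groups $G_{\Gamma_1}$ and $G_{\Gamma_2}$ are commensurable.
\item The groups $G_{\Gamma_1}$ and $G_{\Gamma_2}$ are measure equivalent.
\item The instance has no solution.
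\end{enumerate}
\end{theointro}

\begin{corintro}\label{cor:main}
Measure equivalence of right-angled Artin groups is undecidable, and so is their commensurability. The same holds for right-angled Coxeter groups.
\end{corintro}

More precisely, the pairs of graphs whose groups are not measure equivalent do not form a recursively enumerable set. So no effective list of computable invariants separates all measure equivalence classes, and likewise for commensurability classes.

\paragraph*{Orbit equivalence and von Neumann algebras.} Say that two groups are \emph{orbit equivalent} if they have orbit equivalent free ergodic probability measure-preserving actions. Say that they are \emph{$W^*$-equivalent} if they have such actions with isomorphic crossed product von Neumann algebras.

\begin{corintro}\label{cor:oe}
Orbit equivalence and $W^*$-equivalence of right-angled Artin groups are undecidable.
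\end{corintro}

\paragraph*{Comparison with earlier work.} Isomorphism of right-angled Artin groups is decidable, as it amounts to isomorphism of the graphs \cite{Dro}. Their commensurability classification has been a long-standing problem. Huang solved it for groups with finite outer automorphism group \cite{Hua} and for some larger classes \cite{Hua2}. Casals-Ruiz, Kazachkov and Zakharov treated trees of diameter $4$ and paths \cite{CKZ1,CKZ2}, using a system of linear equations and inequalities attached to a pair of trees. In \cite[Section~1.3]{CKZ2} they ask whether such a system characterizes commensurability for all right-angled Artin groups, and point out that this would make the problem decidable. Corollary~\ref{cor:main} rules out any computable system of this kind.

For graphs without induced squares, Abgrall, Gurieva and Horbez \cite{AGH} recently showed that the existence of a measurable \emph{embedding} between two right-angled Artin groups is decidable. They record the measure equivalence classification in that class as open. Theorem~\ref{theo:main} shows that the two questions behave in opposite ways.

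\paragraph*{A word on the proof.} The link between groups and computation is a problem about probability measures. Let $V$ be a free abelian group of finite rank. A \emph{character} of $V$ is a homomorphism $\lambda:V\to\bbR_{>0}$, written $x\mapsto\lambda^x$, and $\widehat V$ is the space of characters. A positive measure on $\widehat V$ is \emph{rational} if it has finite support and rational weights, and the characters in its support take rational values.

\begin{defintro}
A \emph{balance system} consists of a nontrivial free abelian group $V$ of finite rank, an element $\Omega\in V$, and finitely many pairs $(U_j,R_j)$, where $U_j\subseteq V$ is a subgroup, $R_j\in V$, and $\Omega-R_j\in U_j$. A \emph{solution} is a Borel probability measure $\mu$ on $\widehat V$ such that
\[\int f(\lambda_{|U_j})\,\lambda^{R_j}\,d\mu(\lambda)=\int f(\lambda_{|U_j})\,d\mu(\lambda)\]
for every $j$ and every Borel function $f\ge0$ on $\widehat{U_j}$. The \emph{index} of the solution is $\int\lambda^\Omega d\mu$.
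\end{defintro}

The Dirac mass at the trivial character is always a solution, of index $1$. Theorem~\ref{theo:main} is the combination of the next two statements.

\begin{theointro}\label{theo:groups}
From a balance system one can compute two finite, connected, transvection-free graphs $\Gamma_1,\Gamma_2$ without induced squares, with the following properties.
\begin{enumerate}
\item If $G_{\Gamma_1}$ and $G_{\Gamma_2}$ are measure equivalent, then the system has a solution of index $2$.
\item If the system has a rational solution of index $2$, then $G_{\Gamma_1}$ and $G_{\Gamma_2}$ are commensurable.
\end{enumerate}
\end{theointro}

\begin{theointro}\label{theo:systems}
From an instance of the infinite Post correspondence problem one can compute a balance system with the following properties.
\begin{enumerate}
\item If the instance has a solution, then every solution of the system has index at most $1$.
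\item Otherwise, the system has a rational solution of index $2$.
\end{enumerate}
\end{theointro}

Here is the group-theoretic picture behind Theorem~\ref{theo:groups}. In the transvection-free case, a commensuration sends a power $v^p$ of a conjugate of a generator to a power $w^q$ of another such element. The ratio $|p/q|$ is a \emph{stretch factor}. It depends on the conjugate, so it should be viewed as a random variable. Starting from the main result of \cite{HH}, we define these variables for an arbitrary coupling, with no integrability assumption. Our graphs are built around a large clique, with two kinds of attachments. The first forces a product of stretch factors to equal $1$ almost surely. The second only forces such a product to have conditional expectation $1$, given the remaining factors. Together they realize every balance system.

For Theorem~\ref{theo:systems}, observe that if $\mu$ is a solution, then $\Phi(x)=\log\int\lambda^xd\mu$ is convex, and $\Phi(x+R_j)=\Phi(x)$ on the span of $U_j$. Alternating these identities with convexity propagates the inequality $\Phi\le0$ along the orbits of an iterated function system that encodes the instance. When the instance has no solution, compactness gives a finite certificate of this fact, and we turn the certificate into a rational measure.

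Several of these ideas have predecessors. Stretch factors of standard lines, and their control by counting complementary components in the extension graph, are used for quasi-isometries by Huang \cite{Hua,Hua2}, and stretch factors also appear in work of Margolis \cite{Mar}. The unknowns in \cite{CKZ1,CKZ2} can be read as mixed moments of two adjacent stretch factors. Inducing couplings between stabilizers is a technique of Kida \cite{Kid2}, used for right-angled Artin groups in \cite{HH2,EH}. The encoding of correspondence problems by iterated function systems is due to Dube \cite{Dub}. Adding quadratic coordinates to protect a computation against convex combinations is an idea used by Monniaux \cite{Mon}.

\paragraph*{Open questions.}
\begin{enumerate}
\item The dimension of our groups grows with the instance. Are measure equivalence and commensurability undecidable in some fixed dimension?
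\item Can a balance system have a solution of index $2$ but no rational one? This could lead to transvection-free right-angled Artin groups that are measure equivalent without being commensurable.
\end{enumerate}

\paragraph*{Organization of the paper.} Section~\ref{sec:background} collects background. Section~\ref{sec:systems}, which involves no group theory, proves Theorem~\ref{theo:systems}. Section~\ref{sec:graphs} constructs the graphs. The two halves of Theorem~\ref{theo:groups} are proved in Sections~\ref{sec:me} and~\ref{sec:comm}, and the latter ends with the proofs of the main results.

\section{Background on right-angled Artin groups and couplings}\label{sec:background}

We first fix notation and recall the result of \cite{HH} on which we rely. See \cite[Section~1]{HH} for the standard facts quoted below.

\subsection{Extension graphs}

We identify an induced subgraph $W$ of $\Gamma$ with its vertex set. We write $G_W$ for the subgroup it generates, and $\mathsf S_W\subseteq\mathsf S_\Gamma$ for the corresponding Salvetti complexes. One has $G_W\cap G_{W'}=G_{W\cap W'}$. The cosets $gG_W$ are vertex sets of convex subcomplexes of the $\mathrm{CAT}(0)$ cube complex $\widetilde{\mathsf S}_\Gamma$. They therefore have the \emph{Helly property}: finitely many such cosets that meet pairwise have a common element.

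The \emph{extension graph} $\Gamma^e$ of \cite{KK} has a vertex $v$ for each conjugate $Z_v$ of the cyclic group generated by a standard generator. Two distinct vertices are adjacent when their groups commute. The group $G_\Gamma$ acts on $\Gamma^e$, and we view $\Gamma$ as a subgraph of $\Gamma^e$. Every vertex is a translate of a unique vertex of $\Gamma$, called its \emph{type}, and every edge is a translate of an edge of $\Gamma$. The stabilizer of $v\in\Gamma$ is $G_{\st(v)}$. By the Helly property, every clique $Q$ of $\Gamma^e$ is a translate of a clique of $\Gamma$. We let $A_Q=\prod_{v\in Q}Z_v$.

Let $W\subseteq\Gamma$ be nonempty and connected, and let $W^+=\bigcup_{w\in W}\st(w)$. A \emph{$W$-component} is a connected component of the subgraph of $\Gamma^e$ induced by the vertices whose type lies in $W$.

\begin{lemma}\label{lemma:components}
\begin{enumerate}
\item If $S$ is a clique of $\Gamma^e$ none of whose types lies in $W^+$, then $A_S$ acts freely on the set of $W$-components.
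\item Let $F\subseteq W^+\setminus W$ be nonempty, and let $F'=\bigcap_{u\in F}\st(u)$. The $W$-components that contain a neighbor of each vertex of $F$ are exactly the $G_{F'}$-translates of the one containing $W$. The stabilizer of the latter is $G_{W^+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each generator of $G_{W^+}$ fixes a vertex of $W$, so $G_{W^+}\cdot W$ is connected. Every edge at $w\in W$ is a $G_{\st(w)}$-translate of an edge of $\Gamma$, so $G_{W^+}\cdot W$ is a $W$-component. Its stabilizer is $G_{W^+}$, because this group contains the stabilizers of the vertices of $W$. All $W$-components are translates of this one.

In the abelianization of $G_\Gamma$, the group $A_S$ injects and meets the image of $G_{W^+}$ trivially. This proves the first assertion.

If $gG_{W^+}\cdot W$ contains a neighbor of $u\in F$, then $gG_{W^+}$ meets $G_{\st(u)}$. If this holds for all $u\in F$, then $gG_{W^+}$ meets $G_{F'}$ by the Helly property. Conversely, $G_{F'}$ fixes $F$, and $W$ contains a neighbor of each vertex of $F$.
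\end{proof}

\subsection{Couplings}

\begin{theo}[Horbez--Huang \cite{HH}]\label{theo:hh}
Let $G=G_\Gamma$ and $H=G_\Lambda$ be non-cyclic transvection-free right-angled Artin groups, and let $\Sigma$ be a coupling between them. After discarding a null set, there is a Borel family of graph isomorphisms $\theta_x:\Gamma^e\to\Lambda^e$, indexed by $x\in\Sigma$, such that $\theta_{(g,h)x}=h\circ\theta_x\circ g^{-1}$ for all $(g,h)\in G\times H$.
\end{theo}

As \cite{HH} is written in terms of groupoids, let us explain the translation. Choose fundamental domains for $G$ and $H$ whose intersection $U$ meets almost every $(G\times H)$-orbit \cite[Lemma~2.27]{Kid-survey}. The restriction of $(G\times H)\ltimes\Sigma$ to $U$ has action-type cocycles $\rho_G,\rho_H$ towards $G$ and $H$. The proof of \cite[Theorem~3.19]{HH} constructs isomorphisms $\theta_x$ for almost all $x\in U$, with the following property. For each vertex $v$, on the pieces of a countable partition of $U$, the vertex $\theta_x(v)$ is constant and its $\rho_H$-stabilizer equals the $\rho_G$-stabilizer of $v$. By \cite[Lemma~3.14]{HH}, this property determines $\theta_x(v)$ almost everywhere, also on subsets of $U$. Conjugating stabilizers by $(g,h)$ thus gives $\theta_{(g,h)x}(gv)=h\theta_x(v)$ for almost all $x\in U\cap(g,h)^{-1}U$. Hence $\theta$ extends equivariantly to a conull subset of $\Sigma$.

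We also use Gaboriau's theorem \cite{Gab} that the $\ell^2$-Betti numbers of two coupled groups are proportional to the measures of their fundamental domains. If the groups have finite classifying spaces, the same then holds for their Euler characteristics.

\section{Balance systems and the correspondence problem}\label{sec:systems}

In this section we prove Theorem~\ref{theo:systems}. We first encode the instance by inequalities, and then convert these into a balance system.

Let $V$ be free abelian of finite rank, and let $V_\bbR=V\otimes\bbR$. Characters extend to $V_\bbR$. A \emph{gauge} is a convex lower semicontinuous function $\Phi:V_\bbR\to\bbR\cup\{+\infty\}$ with $\Phi(0)=0$. For any probability measure $\mu$ on $\widehat V$, the function $x\mapsto\log\int\lambda^xd\mu$ is a gauge, by H\"older's inequality and Fatou's lemma.

A \emph{triple} $(a,b,D)$ consists of two elements and a subgroup of $V$. For a rational measure $\mu$, we write $\mu[a|D]$ for the image of the measure $\lambda^a\,d\mu(\lambda)$ under the restriction map $\widehat V\to\widehat D$. Its support does not depend on $a$. A subset of $\widehat V$ is \emph{symmetric} if it is invariant under $\lambda\mapsto\lambda^{-1}$.

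\subsection{Encoding an instance by inequalities}

\begin{prop}\label{prop:inequalities}
From an instance one can compute $V$, an element $t\in V$ and a finite set $\calt$ of triples, with the following properties.
\begin{enumerate}
\item Assume that the instance has a solution. If a gauge $\Phi$ satisfies $\Phi(b+d)\le\Phi(a+d)$ for all $(a,b,D)\in\calt$ and $d\in D_\bbR$, then $\Phi(t)\le0$.
\item Assume that it has none. Then there is a rational probability measure $\mu$ with symmetric support such that $\int\lambda^td\mu>2$, and such that for each $(a,b,D)\in\calt$ one has $\mu[b|D]<\mu[a|D]$ at every point of the support of these measures.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a self-affine set.} Identify $\mathsf B$ with $\{1,\dots,\beta-2\}$ for an integer $\beta\ge3$. For a finite or infinite word $x=x_1x_2\cdots$ over $\mathsf B$, let $[x]=\sum x_i\beta^{-i}$. Distinct infinite words have distinct values. Let
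\[q(\xi,\eta)=(\xi,\eta,\xi^2,\xi\eta,\eta^2),\]
and let $\kappa$ be the linear form on $\bbR^5$ with $\kappa(q(\xi,\eta))=(\xi-\eta)^2$. For an infinite word $\omega$ over $\mathsf A$, put $z(\omega)=q([\sigma_1(\omega)],[\sigma_2(\omega)])$. These points form a compact subset $K$ of the cube $B=[0,1]^5$. We have $\kappa\ge0$ on $K$, and the instance has a solution if and only if $\kappa$ vanishes at some point of $K$.

For $w\in\mathsf A^*$, let $L_w$ be the rational affine self-map of $\bbR^5$ defined by
\[L_w(q(\xi,\eta))=q\big([\sigma_1(w)]+\beta^{-|\sigma_1(w)|}\xi,\ [\sigma_2(w)]+\beta^{-|\sigma_2(w)|}\eta\big).\]
Then $L_{ww'}=L_w\circ L_{w'}$ and $L_w(z(\omega))=z(w\omega)$. The entries of the linear part of $L_w$ are bounded by $2\beta^{-|w|}$. Let $z_*=z(\omega_*)$ for some constant word $\omega_*$. This point is rational, and the points $L_w(z_*)$ are dense in $K$.

\medskip\noindent\emph{Step 2: the triples.} Let $E_0,E_1$ be two copies of $\bbR^5$, and let $E_2=0$. We consider the following \emph{rules} $\rho=(i,o,Z)$, where $i\ne o$ and $Z\subseteq E_i\times E_o$ is a rational polytope:
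\begin{itemize}
\item for $i\in\{0,1\}$ and $\mathsf a\in\mathsf A$, the rule $(i,1-i,\{(z,L_{\mathsf a}z):z\in B\})$;
\item the \emph{final rule} $(0,2,(B\cap\ker\kappa)\times\{0\})$.
\end{itemize}
Let $E$ be the direct sum of $E_0$, $E_1$ and a vector space with basis $s_0,s_1,s_2$ and $u_\rho,v_\rho$, where $\rho$ ranges over the rules. Put $t=s_2$ and $m_\rho=(u_\rho+v_\rho)/2$. The set $\calt$ consists of the following triples:
\begin{enumerate}
\item[(a)] $(s_i,u_\rho,E_i)$ for each rule $\rho=(i,o,Z)$;
\item[(b)] $(m_\rho,s_o,E_o)$ for each rule $\rho=(i,o,Z)$;
\item[(c)] $(0,v_\rho+2z'-z,0)$ for each rule $\rho=(i,o,Z)$ and each vertex $(z,z')$ of $Z$;
\item[(d)] $(0,s_k+z_*,0)$ for $k\in\{0,1\}$, with $z_*$ viewed in $E_k$.
\end{enumerate}
Here $V$ is any finitely generated group of rational vectors that spans $E$ and contains all the vectors listed, and $E_k$ stands for $E_k\cap V$.

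\medskip\noindent\emph{Step 3: the first assertion.} Let $\Phi$ be as in the statement, let $\rho=(i,o,Z)$, and let $(z,z')\in Z$. By (c) and convexity, $\Phi(v_\rho+2z'-z)\le0$. Using (b), convexity and (a), we get
\begin{equation}\label{eq:rule}
\Phi(s_o+z')\le\Phi(m_\rho+z')\le\tfrac12\Phi(u_\rho+z)+\tfrac12\Phi(v_\rho+2z'-z)\le\tfrac12\Phi(s_i+z).
\end{equation}
Starting from (d), an induction on $|w|$ gives $\Phi(s_k+L_wz_*)\le0$ for $k\in\{0,1\}$. By lower semicontinuity, $\Phi(s_0+z)\le0$ for all $z\in K$. If $K$ meets $\ker\kappa$, then \eqref{eq:rule} for the final rule gives $\Phi(t)\le0$.

\medskip\noindent\emph{Step 4: a finite certificate.} From now on we assume that $\kappa>0$ on $K$. The \emph{slope} of an affine function is its linear part. We claim that there are finite sets $\cala_k$ of rational affine functions on $E_k$, with $\cala_2$ reduced to the constant $1$, such that:
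\begin{enumerate}
\item[(i)] for each rule $(i,o,Z)$ and each $\ell'\in\cala_o$, there is a \emph{partner} $\ell\in\cala_i$ with $2\ell'(z')<\ell(z)$ for all $(z,z')\in Z$;
\item[(ii)] $\ell(z_*)<0$ for all $\ell$ in $\cala_0$ or $\cala_1$;
\item[(iii)] the set of slopes of $\cala_k$ contains $0$ and is closed under negation.
\end{enumerate}
Choose an integer $c$ such that $\ell_\emptyset=3-c\kappa$ is at most $-3$ on $K$. For $w\in\mathsf A^*$, put
\[\ell_w=2^{|w|}(\ell_\emptyset\circ L_w+1)-1,\qquad\text{so that}\qquad\ell_{w\mathsf a}=2\,\ell_w\circ L_{\mathsf a}+1.\]
All these functions are negative on $K$. The set $L_w(B)$ meets $K$, and its diameter tends to $0$ uniformly as $|w|\to\infty$. So there is $n$ such that, for $|w|=n+1$, we have $\ell_\emptyset\circ L_w\le-2$ on $B$, and hence $\ell_w\le-3$ on $B$.

Let $\cala_0=\cala_1$ consist of the constant $-2$ and of the functions $\ell_w$ and $-\ell_w-c'$ with $|w|\le n$, where $c'$ is a large integer. Then (ii) and (iii) hold. For the final rule, $\ell_\emptyset$ is a partner of $1$. For a rule with letter $\mathsf a$, the function $\ell_{w\mathsf a}$ is a partner of $\ell_w$ when $|w|<n$, and the constant $-2$ is a partner of all other functions. This proves the claim.

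Fix a partner $\ell$ for each pair $(\rho,\ell')$. Fix also a rational $\delta>0$ such that $2\ell'(z')+3\delta<\ell(z)$ in every instance of (i).

\medskip\noindent\emph{Step 5: the second assertion.} An affine function on $E$ is freely specified by its slopes on $E_0,E_1$ and its values at the points $0,s_k,u_\rho,v_\rho$. In the following list, all unspecified slopes are $0$ and all unspecified values are $-M$, where $M$ is a large integer:
\begin{itemize}
\item the function $F_*$ with $F_*(0)=0$;
\item for $\ell\in\cala_k$, the function $F_{k,\ell}$ with $F_{k,\ell}(s_k+z)=\ell(z)$ for $z\in E_k$;
\item for $\rho=(i,o,Z)$ and $\ell'\in\cala_o$ with partner $\ell$, the function $F_{\rho,\ell'}$ with
\[F_{\rho,\ell'}(u_\rho+z)=\ell(z)-\delta\quad(z\in E_i),\qquad F_{\rho,\ell'}(m_\rho+z')=\ell'(z')+\delta\quad(z'\in E_o).\]
These two conditions also specify its value at $v_\rho$.
\end{itemize}
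We claim that this family $\calf$ has the following property.
\begin{itemize}
\item[$(*)$] For each $(a,b,D)\in\calt$ and $F\in\calf$, there is $F'\in\calf$ such that $d\mapsto F'(a+d)-F(b+d)$ is a positive constant on $D$.
\end{itemize}
For a triple (a), if $F=F_{\rho,\ell'}$, take $F'=F_{i,\ell}$ with $\ell$ the partner of $\ell'$. Any other $F$ has $F(u_\rho)=-M$, and its slope on $E_i$ is that of some $\ell\in\cala_i$; take $F'=F_{i,\ell}$.

For a triple (b), if $F=F_{o,\ell'}$, take $F'=F_{\rho,\ell'}$. Any other $F$ has $F(s_o)=-M$, and its slope on $E_o$ is that of some $\ell'\in\cala_o$; take $F'=F_{\rho,\ell'}$.

For (c) and (d) we take $F'=F_*$, and we need $F(b)<0$. We have
\[F_{\rho,\ell'}(v_\rho+2z'-z)=2\ell'(z')-\ell(z)+3\delta<0\qquad\text{and}\qquad F_{k,\ell}(s_k+z_*)=\ell(z_*)<0.\]
In all other cases, $F(b)+M$ does not depend on $M$. This proves $(*)$.

We now add to $\calf$ the functions $-F-M'$ for $F\in\calf$, with $M'$ an integer much larger than $M$. By (iii), Property~$(*)$ persists. The slopes of $\calf$ are now closed under negation. Moreover $\max_FF(0)=0$ and $\max_FF(t)\ge1$.

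Let $N$ be a positive integer such that all functions $NF$ are integer-valued on $V$. Define characters $\lambda_F^x=2^{N(F(x)-F(0))}$, and let $\mu=\sum_F2^{NF(0)}\delta_{\lambda_F}$. This measure is rational and has symmetric support. The mass of $\mu[a|D]$ at a point of its support is $\sum2^{NF(a)}$, where $F$ ranges over the functions with a given slope on $D$. By $(*)$, the maximum of $F(a)$ over these functions exceeds the maximum of $F(b)$. So for $N$ large we have $\mu[b|D]<\mu[a|D]$ for all triples, and also $\int\lambda^td\mu>2\int d\mu$. It remains to normalize $\mu$.
\end{proof}

\subsection{From inequalities to equalities}

A gauge $\Phi$ \emph{satisfies} a triple $(a,b,D)$ if $\Phi(a+d)=\Phi(b+d)$ for all $d\in D_\bbR$. A rational measure $\mu$ \emph{satisfies} it if $\mu[a|D]=\mu[b|D]$. A set of triples \emph{bounds} an element $t$ if $\Phi(t)\le0$ for every gauge $\Phi$ that satisfies all of them.

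\begin{lemma}\label{lemma:equalities}
From an instance one can compute $V$, an element $t\in V$ and a finite set $\calt$ of triples, with the following properties. If the instance has a solution, then $\calt$ bounds $t$. Otherwise, $\calt$ is satisfied by two rational probability measures $\mu^+,\mu^-$ that have the same symmetric support, with $\int\lambda^td\mu^\pm=2^{\pm1}$.
\end{lemma}

\begin{proof}
Let $V_0,t_0,\calt_0$ be given by Proposition~\ref{prop:inequalities}. Adjoin a new basis vector $t$ to $V_0$, and add the triple $(t_0,t,0)$ to $\calt_0$. Enumerate the resulting triples as $(a_j,b_j,D_j)$. Adjoin a further basis vector $e_j$ for each $j$ to obtain $V$, and let $\calt$ consist of the triples $(a_j,b_j+e_j,D_j)$ and $(a_j,b_j-e_j,D_j)$.

If a gauge $\Phi$ satisfies $\calt$, convexity gives $\Phi(b_j+d)\le\Phi(a_j+d)$ for all $d\in(D_j)_\bbR$. When the instance has a solution, we get $\Phi(t)\le\Phi(t_0)\le0$.

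Otherwise, take a random character of $V_0$ whose law is given by Proposition~\ref{prop:inequalities}. Choose $\lambda^t\in\{1/3,3\}$ independently, with mean $2^{\pm1}$, and call $\nu^\pm$ the resulting law. The ratios
\[r_j^\pm(\lambda)=\frac{\nu^\pm[a_j|D_j]}{\nu^\pm[b_j|D_j]}(\lambda_{|D_j})\]
are rational and greater than $1$. Let $N$ be an integer larger than twice all of them. Given $\lambda$, choose the values $\lambda^{e_j}\in\{1/N,1,N\}$ independently, with $N$ and $1/N$ equally likely, and with mean $r_j^\pm(\lambda)$. All three values then have positive rational probability, and $\lambda^{-e_j}$ also has mean $r_j^\pm(\lambda)$. The resulting laws $\mu^\pm$ are as required.
\end{proof}

The condition $\Omega-R_j\in U_j$ in a balance system will force us to impose triples four at a time. We prepare for this with an elementary lemma.

\begin{lemma}\label{lemma:vertices}
Let $s_1,\dots,s_r\in V$ be distinct vertices of a convex polytope, and let $M_1,\dots,M_r$ be positive rational numbers. There is a rational measure $\nu$ on $\widehat V$ with $\int\lambda^{s_j}d\nu=M_j$ for all $j$.
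\end{lemma}

\begin{proof}
Choose homomorphisms $f_i:V\to\bbZ$ with $f_i(s_i)>f_i(s_j)$ for all $j\ne i$. The matrix $(N^{f_i(s_j)-f_i(s_i)})_{i,j}$ tends to the identity as the integer $N$ tends to infinity. So for $N$ large, the system $\sum_ic_iN^{f_i(s_j)-f_i(s_i)}=M_j$ has a positive rational solution. Give weight $c_iN^{-f_i(s_i)}$ to the character $N^{f_i}$.
\end{proof}

\begin{lemma}\label{lemma:four}
From an instance one can compute $V$, an element $\Omega\in V$ and a finite set $\calt$ of triples, with the following properties. If the instance has a solution, then $\calt$ bounds $\Omega$. Otherwise, there is a rational probability measure $\mu$ with $\int\lambda^\Omega d\mu=2$ which, for each $(a,b,D)\in\calt$, satisfies the four triples
\begin{equation}\label{eq:four}
(0,b-a,D),\qquad(a,b,D),\qquad(\Omega-b,\Omega-a,D),\qquad(\Omega-b+a,\Omega,D).
\end{equation}
\end{lemma}

\begin{proof}
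Let $V_0$, $t$ and the triples $(a_j,b_j,D_j)$ be given by Lemma~\ref{lemma:equalities}. Let $V=V_0\oplus V_1$, where $V_1$ has a basis consisting of $h$, $\Omega$ and a new vector $e_j$ for each $j$. Let $\calt$ consist of the triples
\[(e_j,h+a_j,D_j),\qquad(e_j,h+b_j,D_j),\qquad(0,h,0),\qquad(h+t,\Omega,0).\]
If a gauge $\Phi$ satisfies $\calt$, then $x\mapsto\Phi(h+x)$ is a gauge on $(V_0)_\bbR$ that satisfies all $(a_j,b_j,D_j)$ and takes the value $\Phi(\Omega)$ at $t$. This proves the first assertion.

Now assume that the instance has no solution. Let $\mu^\pm$ be given by Lemma~\ref{lemma:equalities}, with common support $X$. Let $\cals$ be the set of the vectors $0$, $h$, $e_j$ and $h-e_j$. For $s\in\cals$, define rational measures $\nu^\pm_s$ with support $X$ by
\[\nu^\pm_0=\nu^\pm_h=\mu^\pm,\qquad d\nu^\pm_{e_j}=\lambda^{a_j}d\mu^\pm,\qquad d\nu^\pm_{h-e_j}=\frac{\mu^\pm[0|D_j]}{\mu^\pm[a_j|D_j]}(\lambda_{|D_j})\,d\mu^\pm.\]
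For $c\in\{a_j,b_j\}$ we then have
\begin{equation}\label{eq:nu}
\nu^\pm_0[0|D_j]=\nu^\pm_{h-e_j}[c|D_j]\qquad\text{and}\qquad\nu^\pm_{e_j}[0|D_j]=\nu^\pm_h[c|D_j].
\end{equation}
For $s\in\cals$, let $\nu_s=\nu_s^+$, and let $\nu_{\Omega-s}$ be twice the image of $\nu_s^-$ under $\lambda\mapsto\lambda^{-1}$. As $X$ is symmetric, all these measures have support $X$.

The set $\cals$ is the vertex set of a cross-polytope centered at $h/2$, and $\Omega-\cals$ lies in a parallel hyperplane. So $\cals\cup(\Omega-\cals)$ is the vertex set of a polytope. Apply Lemma~\ref{lemma:vertices} in $V_1$ to the numbers $\nu_s(\{\lambda\})$, separately for each $\lambda\in X$. We obtain a rational measure $\mu$ on $\widehat V=\widehat{V_0}\times\widehat{V_1}$ such that $\mu[s|V_0]=\nu_s$ for all $s\in\cals\cup(\Omega-\cals)$.

For $(a,b)=(e_j,h+c)$, the first two triples of \eqref{eq:four} are satisfied by \eqref{eq:nu} with the sign $+$, and the last two by \eqref{eq:nu} with the sign $-$. Finally, $\int\lambda^xd\mu$ equals $1$ for $x\in\{0,h,\Omega-h-t\}$ and equals $2$ for $x\in\{\Omega,\Omega-h,h+t\}$. This gives all the remaining assertions.
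\end{proof}

\subsection{Construction of the balance system}

\begin{proof}[Proof of Theorem~\ref{theo:systems}]
Let $V_0$, $\Omega_0$ and the triples $(a_j,b_j,D_j)$ be given by Lemma~\ref{lemma:four}. Obtain $V$ from $V_0$ by adjoining two new basis vectors $u_j,u'_j$ for each $j$, and put
\[\Omega=\Omega_0+\sum_j(u_j+u'_j),\qquad w_j=a_j+u_j,\qquad w'_j=\Omega_0-b_j+u'_j.\]
The system has two kinds of pairs:
\begin{itemize}
\item for each new basis vector $u$, the pair $(U,u)$, where $U$ is generated by $V_0$ and the other new basis vectors;
\item for each $j$, the pair $(U_j,R_j)$, where $U_j=D_j+\bbZ w_j+\bbZ w'_j$ and
\[R_j=\Omega-w_j-w'_j=b_j-a_j+\sum_{l\ne j}(u_l+u'_l).\]
\end{itemize}
This is a balance system.

Let $\mu$ be a solution, and let $\Phi(x)=\log\int\lambda^xd\mu$. By the pairs of the first kind, adding a sum of distinct new basis vectors to a point of $(V_0)_\bbR$ does not change the value of $\Phi$. Hence $\Phi(\Omega)=\Phi(\Omega_0)$, and for $d\in(D_j)_\bbR$ we have
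\[\Phi(a_j+d)=\Phi(w_j+d)=\Phi(w_j+d+R_j)=\Phi(b_j+d).\]
If the instance has a solution, then $\Phi(\Omega)\le0$, so the index of $\mu$ is at most $1$.

If the instance has no solution, take a random character of $V_0$ whose law is given by Lemma~\ref{lemma:four}. Fix a large integer $N$. Given this character, choose all the values $\lambda^{w_j},\lambda^{w'_j}\in\{1/N,N\}$ independently, with respective means $\lambda^{a_j}$ and $\lambda^{\Omega_0-b_j}$. This defines a rational probability measure $\mu$ on $\widehat V$. Given $\lambda_{|V_0}$, the variables $\lambda^{u_j},\lambda^{u'_j}$ are independent and have mean $1$. So the equations of the first kind hold, and $\int\lambda^\Omega d\mu=2$.

Each of $\lambda^{w_j}$ and $\lambda^{w'_j}$ takes only two values. On the support of $\mu$, every function of $\lambda_{|U_j}$ is therefore a linear combination of functions $f(\lambda_{|D_j})\lambda^x$ with $x\in\{0,w_j,w'_j,w_j+w'_j\}$. We must check that
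\[\int f(\lambda_{|D_j})\,\lambda^x\,d\mu=\int f(\lambda_{|D_j})\,\lambda^{x+R_j}\,d\mu.\]
The new basis vectors have coefficient $0$ or $1$ in $x$ and in $x+R_j$, so they can be deleted from the exponents. The four resulting identities are those of \eqref{eq:four}. Thus $\mu$ is a solution.
\end{proof}

\section{The graphs associated to a balance system}\label{sec:graphs}

We now fix a balance system $(V,\Omega,(U_j,R_j)_j)$ and a basis of $V$. In this section we construct the graphs of Theorem~\ref{theo:groups} and study their extension graphs. All choices below can be made algorithmically.

\subsection{Construction}

We first build a finite set $C=\big(\bigsqcup_jP_j\big)\sqcup O\sqcup C_0$ and a labeling $\eps:C\to V$. For $P\subseteq C$, we write $\eps(P)$ for the sum of the labels in $P$.
\begin{itemize}
\item The set $P_j$ has at least two elements, its labels generate $U_j$, and $\eps(P_j)=\Omega-R_j$. For instance, use $\Omega-R_j$ together with generators of $U_j$ and their opposites.
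\item The set $O$ has three elements, all labeled $0$.
\item The set $C_0$ is labeled by basis vectors and their opposites, in such a way that $\eps(C)=\Omega$. Each of these labels occurs at least $M+2$ times in $C_0$, where $M\ge1$ bounds the absolute values of the coordinates of all labels in $C$.
\end{itemize}
A \emph{relation} is either a one-element subset of $O$, or a nonempty subset $S\subseteq C\setminus O$ with $\eps(S)=0$.

\begin{lemma}\label{lemma:relations}
\begin{enumerate}
\item For distinct $u,u'\in C$, some relation contains $u'$ but not $u$.
\item If positive numbers $(\lambda_u)_{u\in C}$ satisfy $\prod_{u\in S}\lambda_u=1$ for every relation $S$, then there is a unique $\lambda\in\widehat V$ with $\lambda_u=\lambda^{\eps(u)}$ for all $u\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u'\in O$, take $\{u'\}$. Otherwise, complete $u'$ to a relation using elements of $C_0\setminus\{u,u'\}$. For the second assertion, any two elements of $C_0$ with opposite labels form a relation, so $(\lambda_u)_{u\in C_0}$ comes from a unique character. The relations just constructed then determine the other values.
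\end{proof}

The \emph{core} $\Gamma_0$ is obtained from the complete graph on $C$ by adding the following \emph{outer} vertices.
\begin{itemize}
\item For each $j$, add a vertex $y_j$ joined to the vertices of $P_j$.
\item For each relation $S$, choose distinct $p,p'\in O\setminus S$, and let $Q_S=C\setminus(S\cup\{p,p'\})$, which is nonempty. Add a path from $p$ to $p'$ with three new interior vertices, and join these three vertices to all vertices of $Q_S$. The path and the edge $pp'$ form an induced pentagon $\Pi_S$.
\end{itemize}
Let $Y$ be the set of outer vertices. Choose pairwise distinct odd integers $L_y\ge5$ for $y\in Y$. For $k\in\{1,2\}$, the graph $\Gamma_k$ is obtained from $\Gamma_0$ by attaching $k$ \emph{pendant cycles} of length $L_y$ at each $y\in Y$. Each pendant cycle meets the rest of the graph only in $y$. We write $G_k=G_{\Gamma_k}$.

\subsection{First properties}

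\begin{lemma}\label{lemma:graphs}
Let $k\in\{1,2\}$.
\begin{enumerate}
\item If $S$ is a relation or is empty, then $\bigcap_{u\in C\setminus S}\st(u)=C$.
\item For distinct $u,u'\in C$, some outer vertex is adjacent to $u$ but not to $u'$.
\item The graph $\Gamma_k$ is connected and transvection-free, and has no induced square.
\item The Euler characteristic of $G_k$ is $k|Y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every vertex outside $C$ fails to be adjacent to at least two vertices of $C$, one of which lies in $O$. No relation contains two such vertices, which proves (1). For (2), take a relation $S$ containing $u'$ but not $u$, and use one of the outer vertices of $\Pi_S$.

Connectedness is clear. If $v$ lies on a pendant cycle, then $v$ is the only vertex whose star contains both neighbors of $v$ on that cycle. If $v\in C$ and $w\ne v$, then $\lk(v)\not\subseteq\st(w)$: this follows from (2) when $w\in C$, and from the first sentence of the proof otherwise. So $\Gamma_k$ is transvection-free.

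An induced square would lie in the core and have at most two vertices in $C$, necessarily consecutive. Its outer vertices would span a connected graph with at least two vertices, so they would lie in a single $\Pi_S$. The square would then be contained in the join of $\Pi_S$ with the clique $Q_S$, which has no induced square.

Finally, $\chi(G_k)=\sum_Q(-1)^{|Q|}$, where $Q$ ranges over all cliques, including the empty one. The cliques of the core with a given intersection with $Y$ correspond to the subsets of a nonempty subset of $C$, so their total contribution is zero. Each pendant cycle adds $L_y$ edges and $L_y-1$ vertices, and so contributes $1$.
\end{proof}

A vertex of $\Gamma_k$ is \emph{deep} if its distance to the core is at least $2$. The deep vertices span a disjoint union of paths, one for each pendant cycle.

\begin{lemma}\label{lemma:types}
Let $k,l\in\{1,2\}$. Every isomorphism $\Gamma_k^e\to\Gamma_l^e$ preserves the type of each vertex whose type lies in the core, and sends vertices of deep type to vertices of deep type.
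\end{lemma}

\begin{proof}
Every edge of the core lies in a triangle, and no edge of a pendant cycle does. So the isomorphism preserves the translates of these two kinds of edges. A vertex has its type in $Y$ if and only if it meets edges of both kinds. It has its type in $C$ if and only if it only meets translates of core edges.

For a vertex of type $y\in Y$, consider the closed paths of odd length through it that only use translates of pendant edges. Such a path projects to a wedge of cycles of length $L_y$, so the shortest one has length $L_y$. Hence types in $Y$ are preserved. By Lemma~\ref{lemma:graphs}(2), a type in $C$ is determined by the outer types of its neighbors, so these types are preserved too. Finally, a vertex has deep type if and only if neither it nor any of its neighbors has its type in the core.
\end{proof}

\section{From couplings to solutions}\label{sec:me}

In this section we prove the first assertion of Theorem~\ref{theo:groups}. The first two subsections apply to any coupling $\Sigma$ between non-cyclic transvection-free groups $G=G_\Gamma$ and $H=G_\Lambda$. All functions are Borel and nonnegative, and we discard invariant null sets without comment.

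\subsection{Densities}

Every subgroup $A$ of $G$ or $H$ has a Borel fundamental domain in $\Sigma$. If $X\subseteq\Sigma$ and $f$ are $A$-invariant, we write $\int_{A\bs X}f$ for the integral of $f$ over a fundamental domain for $A$ in $X$.

Let $A\subseteq G$ and $A'\subseteq H$ be subgroups, and let $X$ be $(A\times A')$-invariant. We say that $(A,A')$ is \emph{tame} on $X$ if some strictly positive $(A\times A')$-invariant function has finite integral over both $A\bs X$ and $A'\bs X$. The two integrals then define equivalent $\sigma$-finite measures on the $\sigma$-algebra of invariant sets. So there is an essentially unique invariant function $\delta:X\to(0,\infty)$ such that
\[\int_{A\bs X}f\delta=\int_{A'\bs X}f\]
for all $(A\times A')$-invariant $f$. We call $\delta$ the \emph{density} of $(A,A')$. Tameness and densities pass to invariant subsets.

\begin{lemma}\label{lemma:product}
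Let $A=A_1\times A_2\subseteq G$ and $A'=A'_1\times A'_2\subseteq H$, and let $X$ be $(A\times A')$-invariant. If each pair $(A_i,A'_i)$ is tame on $X$ with density $\delta_i$, then $(A,A')$ is tame on $X$ with density $\delta_1\delta_2$.
\end{lemma}

\begin{proof}
The actions of $A_1\times A'_1$ and $A_2\times A'_2$ commute, so by uniqueness both $\delta_i$ are $(A\times A')$-invariant. Let $f_i$ witness the tameness of $(A_i,A'_i)$.

The functions $F_1=\sum_{a\in A_2}f_1\circ a$ and $F_2=\sum_{a\in A_1}f_2\circ a$ are positive and integrable on $A\bs X$, and $F_i$ is $A'_i$-invariant. The existence of $F_2$ shows that the measure on $A\bs X$ is $\sigma$-finite on the $A'_2$-invariant sets. The conditional expectation of $F_1$ with respect to these sets is positive, integrable and $A'$-invariant. We obtain a similar function on $A'\bs X$ by symmetry. The minimum of the two shows that $(A,A')$ is tame.

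Let $\psi=f_1/F_1$ and $\psi'=f_2/\sum_{a\in A'_1}f_2\circ a$. The last denominator is finite almost everywhere, being integrable on $A'\bs X$. The function $\psi$ is $(A_1\times A'_1)$-invariant and sums to $1$ along $A_2$-orbits. The function $\psi'$ is $(A_2\times A'_2)$-invariant and sums to $1$ along $A'_1$-orbits. For every $(A\times A')$-invariant $f$, we get
\begin{align*}
\int_{A\bs X}f\delta_1\delta_2&=\int_{A_1\bs X}f\delta_1\delta_2\psi=\int_{A'_1\bs X}f\delta_2\psi=\int_Xf\delta_2\psi\psi'\\
&=\int_{A_2\bs X}f\delta_2\psi'=\int_{A'_2\bs X}f\psi'=\int_{A'\bs X}f.\qedhere
\end{align*}
\end{proof}

\subsection{Stretch factors}

Let $\theta$ be given by Theorem~\ref{theo:hh}. For a map $\varphi$ from a finite set of vertices of $\Gamma^e$ to $\Lambda^e$, let $\Sigma_\varphi$ be the set of all $x\in\Sigma$ such that $\theta_x$ extends $\varphi$.

\begin{prop}\label{prop:stretch}
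There are functions $\lambda_v:\Sigma\to(0,\infty)$, indexed by the vertices of $\Gamma^e$, with the following properties.
\begin{enumerate}
\item One has $\lambda_{gv}((g,h)x)=\lambda_v(x)$ for all $(g,h)\in G\times H$.
\item Let $\varphi$ be a bijection from a clique $Q$ of $\Gamma^e$ to a clique of $\Lambda^e$. Then $(A_Q,A_{\varphi(Q)})$ is tame on $\Sigma_\varphi$, with density $\lambda_Q:=\prod_{v\in Q}\lambda_v$.
\end{enumerate}
\end{prop}

\begin{proof}
If $v\in\Gamma$, transvection-freeness gives $\bigcap_{u\in\st(v)}\st(u)=\{v\}$. So the star of any vertex $v$ of $\Gamma^e$ contains a finite set $F_v\ni v$ whose pointwise stabilizer is $Z_v$. The same holds in $\Lambda^e$.

Fix $v\in\Gamma^e$ and $w\in\Lambda^e$, and let $X=\{x:\theta_x(v)=w\}$. Given $x\in X$, let $\varphi$ be the restriction of $\theta_x$ to $F_v\cup\theta_x^{-1}(F_w)$. The domain and the image of $\varphi$ lie in the stars of $v$ and $w$, so their pointwise stabilizers are $Z_v$ and $Z_w$. By equivariance of $\theta$, the set $\Sigma_\varphi$ is $(Z_v\times Z_w)$-invariant, and the maps $Z_v\bs\Sigma_\varphi\to G\bs\Sigma$ and $Z_w\bs\Sigma_\varphi\to H\bs\Sigma$ are injective. Both quotients of $\Sigma_\varphi$ thus have finite measure. Countably many such sets cover $X$, so $(Z_v,Z_w)$ is tame on $X$.

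We define $\lambda_v$ on $X$ to be the density of this pair. The first assertion follows from the uniqueness of densities, and the second from Lemma~\ref{lemma:product} by induction on $|Q|$.
\end{proof}

We call $\lambda_v$ the \emph{stretch factor} of $v$. If the roles of $G$ and $H$ are exchanged, the stretch factor of $\theta_x(v)$ at $x$ is $\lambda_v(x)^{-1}$.

\subsection{Rigid products of stretch factors}

From now on, $\Sigma$ is a coupling between the groups $G_1$ and $G_2$ of Section~\ref{sec:graphs}.

\begin{lemma}\label{lemma:rigid}
If $S$ is a relation, or if $S=\{y\}$ with $y\in Y$, then $\lambda_S=1$ almost everywhere.
\end{lemma}

\begin{proof}
In each case we define a finite set $F\subseteq\Gamma_1$ of vertices adjacent to all of $S$, and a notion of \emph{piece} in $\Gamma_1^e$ and $\Gamma_2^e$.
\begin{itemize}
\item If $S$ is a relation, let $F=C\setminus S$. The pieces are the $W$-components, where $W=\Pi_S\cap Y$.
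\item If $S=\{y\}$, let $F$ consist of the two neighbors of $y$ on one pendant cycle. The pieces are the $W$-components, where $W$ ranges over the paths of deep vertices of all pendant cycles.
\end{itemize}
By Lemma~\ref{lemma:types}, isomorphisms of extension graphs send pieces to pieces. By Lemma~\ref{lemma:components}(1), the group $A_{S'}$ acts freely on the set of pieces whenever $S'$ is a clique of type $S$.

Let $\calb(F)$ be the set of pieces that contain a neighbor of each vertex of $F$. We claim that $\calb(F)$ is a single $A_S$-orbit. In the first case, Lemmas~\ref{lemma:components}(2) and~\ref{lemma:graphs}(1) show that it is the orbit under $A_C=A_S\times A_F$ of the piece containing $W$. This piece is fixed by $A_F$, since $F\subseteq W^+$. In the second case, only the path $W$ on the chosen cycle contributes to $\calb(F)$. The stars of the two vertices of $F$ intersect in $\{y\}$, so Lemma~\ref{lemma:components}(2) applies directly.

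Now let $\varphi$ be defined on $S\cup F$, with $\Sigma_\varphi\ne\emptyset$. For $x\in\Sigma_\varphi$, the map $\theta_x$ induces a bijection $\calb(F)\to\calb(\varphi(F))$. Fix $b\in\calb(F)$ and $b'\in\calb(\varphi(F))$, and let $D=\{x\in\Sigma_\varphi:\theta_x(b)=b'\}$. By transitivity, $D$ meets every $A_S$-orbit in $\Sigma_\varphi$. By freeness, it meets every $A_{\varphi(S)}$-orbit at most once. For every $(A_S\times A_{\varphi(S)})$-invariant function $f$, Proposition~\ref{prop:stretch} gives
\[\int_{A_S\bs\Sigma_\varphi}f\ \le\ \int_Df\ \le\ \int_{A_{\varphi(S)}\bs\Sigma_\varphi}f\ =\ \int_{A_S\bs\Sigma_\varphi}f\lambda_S.\]
By tameness, $\lambda_S\ge1$ almost everywhere on $\Sigma_\varphi$, and hence on $\Sigma$. By equivariance, the same holds for every clique of type $S$. The argument applies equally with $G_1$ and $G_2$ exchanged. As $\theta_x(S)$ has type $S$, this gives $\lambda_S\le1$.
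\end{proof}

\subsection{The law of the stretch factors}

\begin{proof}[Proof of Theorem~\ref{theo:groups}(1)]
Normalize the measure so that $G_1\bs\Sigma$ has measure $1$. By Lemma~\ref{lemma:graphs}(4) and Gaboriau's theorem, $G_2\bs\Sigma$ has measure $2$.

The core is a subgraph of both extension graphs. For a clique $P$ of the core, let $\Sigma_P$ be the set of all $x$ such that $\theta_x$ is the identity on $P$. Let $N_k(P)$ be the pointwise stabilizer of $P$ in $G_k$.

Let $Q\supseteq P$ be a clique of the core which is maximal in $\Gamma_1$ and $\Gamma_2$. Then $N_k(Q)$ is the copy of $A_Q$ in $G_k$. Let $x\in\Sigma_P$. By Lemma~\ref{lemma:types}, the map $\theta_x^{-1}$ agrees on $Q$ with an element of $G_1$. This element lies in $N_1(P)$ and is unique modulo $N_1(Q)$. So every $N_1(P)$-orbit in $\Sigma_P$ meets $\Sigma_Q$ in exactly one $N_1(Q)$-orbit. The same holds for $G_2$. Together with Proposition~\ref{prop:stretch}, this shows that for every $(N_1(P)\times N_2(P))$-invariant function $f$,
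\begin{equation}\label{eq:transport}
\int_{N_1(P)\bs\Sigma_P}f=\int_{N_1(Q)\bs\Sigma_Q}f\qquad\text{and}\qquad\int_{N_2(P)\bs\Sigma_P}f=\int_{N_1(Q)\bs\Sigma_Q}f\lambda_Q.
\end{equation}

Take $P=\emptyset$, $Q=C$ and $f=1$. We find that $X=N_1(C)\bs\Sigma_C$ is a probability space, and that $\int_X\lambda_C=2$. By Lemmas~\ref{lemma:rigid} and~\ref{lemma:relations}, for almost every $x\in X$ there is a unique character $\lambda(x)$ with $\lambda_u(x)=\lambda(x)^{\eps(u)}$ for all $u\in C$. Let $\mu$ be the law of $\lambda(x)$. As $\eps(C)=\Omega$, we have $\int\lambda^\Omega d\mu=2$.

Now take $P=P_j$, and let $f$ be a function of $(\lambda_u)_{u\in P}$. By Proposition~\ref{prop:stretch}(1), both $f$ and $f\lambda_P$ are $(N_1(P)\times N_2(P))$-invariant. We apply \eqref{eq:transport} to the two maximal cliques $C$ and $Q=P\cup\{y_j\}$. Since $\lambda_{y_j}=1$, we get
\[\int_Xf\lambda_C=\int_{N_2(P)\bs\Sigma_P}f=\int_{N_1(Q)\bs\Sigma_Q}f\lambda_P=\int_{N_1(P)\bs\Sigma_P}f\lambda_P=\int_Xf\lambda_P.\]
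Replacing $f$ by $f/\lambda_P$ gives $\int_Xf\lambda_{C\setminus P}=\int_Xf$. The labels of $P$ generate $U_j$, and $\eps(C\setminus P)=R_j$. So $\mu$ is a solution of the balance system, of index $2$.
\end{proof}

\section{From rational solutions to commensurations}\label{sec:comm}

To prove the second assertion of Theorem~\ref{theo:groups}, we build homotopy equivalent finite covers of the two Salvetti complexes. We repeatedly use the fact that changing an attaching map by a homotopy does not change the homotopy type relative to the space to which one attaches \cite[Proposition~0.18]{Hat}.

\subsection{A sliding lemma}

Let $T$ be a finite complex. A \emph{connector} over $T$ is a finite complex $Z$ with two homotopic embeddings $i_0,i_1:T\to Z$ onto disjoint subcomplexes, called its \emph{ends}. Let $f_1,\dots,f_r$ be maps from $T$ to a complex $X$. Let $\Theta$ be a finite oriented graph with vertex set $\{1,\dots,r\}$, possibly with loops and multiple edges. We form $X(\Theta)$ by attaching one copy of $Z$ for each edge of $\Theta$. For an edge from $\alpha$ to $\alpha'$, the two ends are attached by maps homotopic to $f_\alpha$ and $f_{\alpha'}$.

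\begin{lemma}\label{lemma:sliding}
If $\Theta$ and $\Theta'$ are connected and have the same number of edges, then $X(\Theta)$ and $X(\Theta')$ are homotopy equivalent relative to $X$. The equivalence matches the natural maps from the copies of $Z$ bijectively, up to homotopy.
\end{lemma}

\begin{proof}
Insert a cylinder $T\times[0,1]$ between each end and $X$. Up to homotopy, we can assume that these cylinders are attached to $X$ by the maps $f_\alpha$ themselves, and to the copies of $Z$ by $i_0$ only. The resulting space is the union of $X$, of $T\times\Theta$ glued to $X$ by $f_\alpha$ along each $T\times\{\alpha\}$, and of copies of $Z$ glued along $T\times\{m\}$ for the midpoints $m$ of the edges. As $\Theta$ is connected, we can slide all copies of $Z$ to $T\times\{1\}$. Finally, $\Theta$ and $\Theta'$ are homotopy equivalent relative to their vertices, because they are connected and have the same Euler characteristic. Each of these steps preserves the homotopy classes of the maps from $Z$.
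\end{proof}

We will also use the following observation. If each of $r$ vertices carries a positive even number of half-edges, then these can be paired to form a connected graph: make one cycle through all the vertices, and close the remaining half-edges into loops.

\subsection{Construction of the covers}

\begin{proof}[Proof of Theorem~\ref{theo:groups}(2)]
Write the rational solution as the uniform distribution on a finite family $(\lambda_\alpha)_{\alpha\in I}$ of characters, with repetitions allowed. Choose an even integer $n>0$ such that all numbers $n\lambda_\alpha^{\eps(u)}$, for $\alpha\in I$ and $u\in C$, are even integers. Put
\[n^1_{\alpha,u}=n\lambda_\alpha^{\eps(u)}\qquad\text{and}\qquad n^2_{\alpha,u}=n.\]
For $P\subseteq C$, let $T_\alpha(P)$ be a copy of $(\bbR/\bbZ)^P$. For $k\in\{1,2\}$, let $\pi_k:T_\alpha(P)\to\mathsf S_P$ be the covering that multiplies the coordinate $u$ by $n^k_{\alpha,u}$.

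The space $X=\bigsqcup_\alpha T_\alpha(C)$ thus has two covering maps $\pi_1,\pi_2$ onto the torus $\mathsf S_C$. The degree of $\pi_2$ is $d=|I|\,n^{|C|}$. The degree of $\pi_1$ is $n^{|C|}\sum_\alpha\lambda_\alpha^\Omega=2d$. Inside $T_\alpha(C)$, the preimage $\pi_k^{-1}(\mathsf S_P)$ is a union of parallel copies of $T_\alpha(P)$. Their number is
\begin{equation}\label{eq:count}
n^{|C\setminus P|}\lambda_\alpha^{\eps(C\setminus P)}\quad\text{for }k=1,\qquad n^{|C\setminus P|}\quad\text{for }k=2.
\end{equation}
Both numbers are even when $P\ne C$.

The complex $\mathsf S_{\Gamma_0}$ is obtained from $\mathsf S_C$ by attaching $\mathsf S_{P_j}\times\mathsf S_{\{y_j\}}$ along $\mathsf S_{P_j}$ for each $j$, and $\mathsf S_{Q_S}\times\mathsf S_{\Pi_S}$ along $\mathsf S_{C\setminus S}$ for each relation $S$. These parts are disjoint outside $\mathsf S_C$, so we can extend the coverings over them separately.

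\medskip\noindent\emph{Step 1: the vertices $y_j$.} Partition $I$ according to the restriction of $\lambda_\alpha$ to $U_j$, and fix a class $I'$. For $\alpha\in I'$, the torus $T_\alpha(P_j)$ and its two covering maps do not depend on $\alpha$; we call this torus $T$. Let $Z=T\times\bbR/2\bbZ$, a connector with ends $T\times\{0\}$ and $T\times\{1\}$. For each $k$, it covers $\mathsf S_{P_j}\times\mathsf S_{\{y_j\}}$, and its two ends form the preimage of $\mathsf S_{P_j}$.

For each $k$, pair the components of $\pi_k^{-1}(\mathsf S_{P_j})$ lying in the tori $T_\alpha(C)$, $\alpha\in I'$, so as to get a connected graph on $I'$. Attach a copy of $Z$ along each pair. Doing this for all classes extends $\pi_k$ over $\mathsf S_{P_j}\times\mathsf S_{\{y_j\}}$.

The equation for $(U_j,R_j)$ says that $\sum_{\alpha\in I'}\lambda_\alpha^{R_j}=|I'|$. Since $\eps(C\setminus P_j)=R_j$, it follows from \eqref{eq:count} that we used equally many connectors for $k=1$ and $k=2$ in each class. By Lemma~\ref{lemma:sliding}, the two extensions are homotopy equivalent relative to $X$.

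\medskip\noindent\emph{Step 2: the pentagons.} Let $S$ be a relation, and let $\{p,p'\}=\Pi_S\cap C$. Let $\widehat{\mathsf S}$ be the cover of $\mathsf S_{\Pi_S}$ defined by the homomorphism to $(\bbZ/n\bbZ)^2$ that sends $p,p'$ to the two basis vectors and kills the other generators. As $\eps(p)=\eps(p')=0$, the preimage of $\mathsf S_{\{p,p'\}}$ in $\widehat{\mathsf S}$ is the cover $T_\alpha(\{p,p'\})$, for every $\alpha$ and both values of $k$.

Attach a copy of $T_\alpha(Q_S)\times\widehat{\mathsf S}$ along each component of $\pi_k^{-1}(\mathsf S_{C\setminus S})$ in $T_\alpha(C)$. This extends $\pi_k$ over $\mathsf S_{Q_S}\times\mathsf S_{\Pi_S}$. As $\eps(S)=0$, there are $n^{|S|}$ such components for both values of $k$, and they are parallel. So the two extensions are again homotopy equivalent relative to $X$.

\medskip
We now have covers $X_1,X_2$ of $\mathsf S_{\Gamma_0}$, of degrees $2d$ and $d$, and a homotopy equivalence $\phi:X_1\to X_2$. Up to homotopy, $\phi$ matches the parts attached in Steps~1 and~2.

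\medskip\noindent\emph{Step 3: the pendant cycles.} Fix $y\in Y$. The preimage of the circle $\mathsf S_{\{y\}}$ in $X_k$ is a union of disjoint oriented circles of the same degree $e$. Here $e=2$ if $y$ is some $y_j$, and $e=1$ otherwise.

We group these circles into \emph{families}. If $y=y_j$, a family consists of the circles $\{x\}\times\bbR/2\bbZ$ in one connector from Step~1. If $y\in\Pi_S$, it consists of the circles $\{x\}\times\gamma$ in one copy of $T_\alpha(Q_S)\times\widehat{\mathsf S}$, for a fixed lift $\gamma\subseteq\widehat{\mathsf S}$ of $\mathsf S_{\{y\}}$. In both cases, $x$ ranges over the preimage of the base vertex in a torus of positive dimension. So each family consists of a positive even number of freely homotopic circles. The families in $X_1$ and in $X_2$ are in bijection, and $\phi$ respects their free homotopy classes.

Let $Z_y$ be the cover of the Salvetti complex of a pendant cycle at $y$ defined by the following homomorphism to $\bbZ/e\bbZ\times\bbZ/2\bbZ$. It sends $y$ to $(1,0)$, one neighbor $y^+$ of $y$ to $(0,1)$, and the other generators to $0$. The preimage of $\mathsf S_{\{y\}}$ in $Z_y$ consists of two circles of degree $e$. They are parallel in the torus covering $\mathsf S_{\{y,y^+\}}$, so $Z_y$ is a connector over the circle.

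For each of the $k$ pendant cycles at $y$ in $\Gamma_k$, pair the lifts of $\mathsf S_{\{y\}}$ in $X_k$ so as to get a connected graph on the set of families, and attach a copy of $Z_y$ along each pair. Doing this for all $y$ yields a finite cover $X'_k$ of $\mathsf S_{\Gamma_k}$. The number of copies of $Z_y$ is $\frac{2d}{2e}$ for $k=1$, and $2\cdot\frac{d}{2e}$ for $k=2$. These numbers agree. Transporting the attaching maps of $X'_1$ by $\phi$ and applying Lemma~\ref{lemma:sliding} for each $y$, we conclude that $X'_1$ and $X'_2$ are homotopy equivalent.

Corresponding connected components of $X'_1$ and $X'_2$ have isomorphic fundamental groups, and these are finite-index subgroups of $G_1$ and $G_2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Given an instance, compute the balance system of Theorem~\ref{theo:systems}, and then the graphs of Theorem~\ref{theo:groups}. Commensurable groups are measure equivalent, so $(1)\Rightarrow(2)$. If the groups are measure equivalent, then the system has a solution of index $2$, so the instance has no solution. This is $(2)\Rightarrow(3)$. If the instance has no solution, then the system has a rational solution of index $2$, so the groups are commensurable. This is $(3)\Rightarrow(1)$.
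\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first statement follows from Theorem~\ref{theo:main} and \cite{Ruo,Fin}. For the second, Davis and Januszkiewicz \cite{DJ} explicitly construct from $\Gamma$ a right-angled Coxeter group commensurable to $G_\Gamma$.
\end{proof}

\subsection{Application to orbit equivalence and $W^*$-equivalence}

\begin{proof}[Proof of Corollary~\ref{cor:oe}]
Let $G_1,G_2$ be the groups associated to an instance. Let $G'_1$ be the kernel of the homomorphism $G_1\to\bbZ/2\bbZ$ that is nontrivial on exactly one standard generator $v$. This is the right-angled Artin group on the double of $\Gamma_1$ along $\st(v)$, see \cite[Example~1.4]{BKS}. By Lemma~\ref{lemma:graphs}, we have $\chi(G'_1)=\chi(G_2)\ne0$.

If the instance has no solution, then $G'_1$ and $G_2$ have isomorphic finite-index subgroups, and the Euler characteristic forces the two indices to agree. Inducing a free ergodic probability measure-preserving action of this common subgroup gives orbit equivalent actions of $G'_1$ and $G_2$. Their crossed products are isomorphic.

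Conversely, $G_2$ is nonabelian and $\Gamma_2$ is not a join. So the crossed product of any free ergodic probability measure-preserving action of $G_2$ has a unique Cartan subalgebra up to unitary conjugacy. This follows from work of Popa and Vaes \cite{PV}, as explained in the proof of \cite[Corollary~3.20]{HH}. Hence $W^*$-equivalence of $G'_1$ and $G_2$ implies their orbit equivalence. That in turn implies that $G_1$ and $G_2$ are measure equivalent, so the instance has no solution by Theorem~\ref{theo:main}.
\end{proof}

\end{document}
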